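\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\disp}{disp}
\newcommand{\Y}{\mathcal Y}
\newcommand{\su}{\mathfrak{su}}

\title{Cocompact lattices of higher rank\\
with a cofinal family of subgroups of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

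\begin{abstract}
Let $G$ be a simple Lie group of real rank at least three and of type $B_n$, $C_n$ or $D_n$, $n\ge10$. We prove that every cocompact lattice in $G$ has finitely many elements whose $N$-th powers generate a finite-index subgroup for every $N$. It follows that the principal congruence subgroups have bounded rank, and that a subgroup of index $i$ has rank $O(\log i/\log\log i)$, which is optimal. Cocompact lattices with such elements exist in all but finitely many simple Lie groups of real rank at least three. For all large $p$ and $q$, we also obtain cocompact lattices in $\SO(p,q)$ in which every finite-index subgroup contains a two-generator subgroup of finite index.
\end{abstract}

\section{Introduction}

The {\it rank} $d(\Gamma)$ of a group $\Gamma$ is the least size of a generating set. For the profinite completion $\widehat\Gamma$ we count topological generators. When $\Gamma$ acts on a metric space $X$, we write $\disp_X(\Gamma)$ for the infimum of $d_X(x,\gamma x)$ over $x\in X$ and $\gamma\ne1$. We call a finite set $\{\gamma_1,\dots,\gamma_k\}\subset\Gamma$ a {\it power system} if
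\[
[\Gamma:\langle\gamma_1^N,\dots,\gamma_k^N\rangle]<\infty
\qquad\text{for every }N\ge1.
\]

Non-uniform irreducible lattices of higher rank have power systems of unipotent elements, by work of Tits, Vaserstein, Raghunathan and Venkataramana; see \cite{Ve}. This is the basis of the next result.

\begin{theorem}[Sharma--Venkataramana \cite{SV}]\label{thm-SV}
Every non-uniform irreducible lattice in a semisimple Lie group of real rank at least two has a finite-index subgroup of rank at most three.
\end{theorem}

For finite-index subgroups of $\SL_n(\mathbb Z)$, $n\ge3$, Meiri \cite{Me} replaced three by two, answering a question of Lubotzky. Lubotzky and Slutsky \cite{LS} deduced from Theorem~\ref{thm-SV} that the rank of a non-uniform lattice of higher rank is at most logarithmic in its covolume. They name two obstacles in the cocompact case: the congruence subgroup problem, which is solved for many types, and the lack of an analogue of Theorem~\ref{thm-SV}. A cocompact lattice has no nontrivial unipotent elements.

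\begin{question}\label{question}
Let $\Gamma$ be a cocompact lattice in a simple Lie group of higher rank. Is there a $k$ such that every finite-index subgroup of $\Gamma$ contains a finite-index subgroup of rank at most $k$? Can one take $k=2$?
\end{question}

In rank one the answer is negative, because bounded rank and large displacement force a group to be free \cite{AD}. Avramidi and Delzant conjectured that in general they force the cohomological dimension to be at most the real rank; see \cite[Conjecture~1.2]{Fu}. This would give a negative answer for every $\Gamma$. Fujiwara \cite{Fu} disproved the conjecture for $\mathbb H^2\times\mathbb H^2$, using fibre products of surface groups. His subgroups are not cofinal among the finite-index subgroups. No family of bounded rank can be cofinal in a product of surface groups, as one sees by projecting to a factor.

We answer the first part of Question~\ref{question} positively for a large class of lattices. The type of a simple Lie group means the type of its complexification, or its own type if it is complex.

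\begin{theorem}\label{main}
Let $G$ be a connected centre-free simple Lie group of real rank at least three, and let $n\ge10$.
\begin{enumerate}
\item If $G$ has type $B_n$, $C_n$ or $D_n$, then every cocompact lattice in $G$ has a power system.
\item If $G$ has type $A_n$, then some cocompact lattice in $G$ has a power system.
\end{enumerate}
\end{theorem}

Only finitely many $G$ of real rank at least three are left out.

\begin{corollary}\label{cor}
Let $\Gamma<G$ be one of these lattices, with a power system of size $k$, and let $X$ be the symmetric space of $G$. Let $\Lambda<\Gamma$ have finite index $i$.
\begin{enumerate}
\item For every $R$, the group $\Lambda$ contains a torsion-free finite-index subgroup $\Delta$ with $d(\Delta)\le k$ and $\disp_X(\Delta)>R$.
\item We have $d(\widehat\Lambda)\le d(\Lambda)\le d(\widehat\Lambda)+k$.
\item In types $B_n,C_n,D_n$, we have $d(\Lambda)=O_\Gamma(\log i/\log\log i)$. Moreover, the principal congruence subgroups of the simply connected arithmetic group attached to $\Gamma$ have bounded rank.
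\end{enumerate}
\end{corollary}

The bound in (3) is sharp \cite[\S4]{LS}. The best earlier bounds that we know for these lattices are close to linear. Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} proved $d(\Lambda)=o(i)$, and Slutsky \cite{Sl} saved a power of $\log i$ in congruence towers. By (1), the conjecture of Avramidi and Delzant fails for all these spaces $X$.

We also answer the second part of Question~\ref{question} for orthogonal groups of large Witt index; see Theorem~\ref{two}. In particular, for all large $p,q$ there are cocompact lattices in $\SO(p,q)$ such that {\it every finite-index subgroup contains a two-generator subgroup of finite index}.

\bigskip

The power systems come from one identity in unitary groups. Let $D$ be a finite-dimensional division algebra over $\mathbb Q$ with an involution, and let $F$ be the fixed field of the involution in the centre. Fix a sign $\epsilon$. A {\it space} is a finite-dimensional right $D$-vector space with a nondegenerate $\epsilon$-Hermitian form. This includes quadratic spaces. Adjoints are denoted by $*$. For an isometric embedding $\varphi:W\to V$ of spaces and $t\in\U(W)$, put
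\[
t_\varphi=1+\varphi(t-1)\varphi^*\in\U(V).
\]
It acts as $t$ on $\varphi W$ and trivially on the orthogonal complement. A {\it quartet} consists of two isometric embeddings $\varphi_1,\varphi_2$ with orthogonal images, together with
\[
\varphi_3=\tfrac35\varphi_1+\tfrac45\varphi_2,\qquad
\varphi_4=\tfrac45\varphi_1-\tfrac35\varphi_2 .
\]
Then $\varphi_3,\varphi_4$ are also isometric embeddings with orthogonal images. For $s\in\End(W)$ we have $\varphi_1s\varphi_1^*+\varphi_2s\varphi_2^*=\varphi_3s\varphi_3^*+\varphi_4s\varphi_4^*$. Hence
\begin{equation}\label{relation}
t_{\varphi_1}t_{\varphi_2}=t_{\varphi_3}t_{\varphi_4}\qquad\text{for every }t\in\U(W).
\end{equation}

For a set $S$ of isometric embeddings, let $\cl(S)$ be the smallest set that contains $S$ and contains the fourth member of a quartet whenever it contains three. Each element of $\cl(S)$ lies in $\cl(S')$ for some finite $S'\subset S$. By \eqref{relation}, the group generated by $\{t_\varphi:\varphi\in S\}$ contains $t_\psi$ for all $\psi\in\cl(S)$. The point is that $\cl(S)$ does not depend on $t$.

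Fix an archimedean place $v_0$ of $F$, put $K=F_{v_0}$, and write $V_K=V\otimes_FK$. A {\it hyperbolic plane} is a nondegenerate $\epsilon$-Hermitian $D_K$-module that is the sum of two simple totally isotropic submodules. Let $V,W$ be spaces of dimensions $m,w$. The pair $(V,W)$ is {\it admissible} if:
\begin{itemize}
\item $V$ is anisotropic, and $\U(V)$ is compact at every archimedean place other than $v_0$;
\item $W_K$ is a hyperbolic plane, and $V_K$ contains three mutually orthogonal hyperbolic planes;
\item $W\perp W$ embeds isometrically in $V$, and $m\ge4w+2$.
\end{itemize}
An example is the quadratic space $W=\langle1,-\sqrt2\rangle$ over $\mathbb Q(\sqrt2)$, with $V=W^{\perp5}$.

\begin{lemma}[Finite-generation lemma]\label{key}
Let $(V,W)$ be admissible and let $\Gamma<\U(V)$ be an arithmetic subgroup. Let $\Y$ be the union of the $\Gamma$-orbits of the four members of a quartet. Then $\Y\subset\cl(S)$ for some finite set $S\subset\Y$.
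\end{lemma}

For a suitable $t$, the elements $t_\varphi^N$ with $\varphi\in S$ then generate a normal subgroup of $\Gamma$, and Margulis' normal subgroup theorem applies. We prove the lemma in Section~\ref{keyproof}, using Ratner's theorem.

The operation $\cl$ is related to the partial Boolean algebras of Conway and Kochen \cite{CK}, who showed that finitely many projections can generate infinitely many through operations on commuting pairs. The reduction of finite generation to a statement about each direction at infinity follows an idea of Bieri, Neumann and Strebel \cite{BNS}.

\section{Embeddings of Hermitian modules}

We begin with two lemmas of linear algebra over $D_K$. Throughout, $(V,W)$ is admissible.

The algebra $D_K$ is simple, or is a product of two simple algebras exchanged by the involution. By Morita equivalence, a Hermitian $D_K$-module amounts to a classical form over $\mathbb R$, $\mathbb C$ or the quaternions in the first case, and to a vector space with its dual in the second. Witt's extension theorem holds in both cases. All hyperbolic planes are isometric, so $W_K\cong-W_K$.

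We write $\SU(M)$ for the derived group of the Zariski identity component of $\U(M)$, and $\SU(M)^\circ$ for its identity component as a Lie group. A property holds {\it generically} if it holds on a nonempty Zariski open set. We fix Euclidean norms on $W_K$ and $V_K$ and use operator norms. A {\it null embedding} is an injective module map $\xi:W_K\to V_K$ with $\xi^*\xi=0$.

\begin{lemma}[General position]\label{general}
Let $M$ be a nondegenerate free Hermitian $D_K$-module of rank $n$, and let $\psi:W_K\to M$ be an isometric embedding. Let $P\subset M$ be isomorphic to a submodule of $D_K^{\,n-w}$.
\begin{enumerate}
\item For generic $g\in\SU(M)$ we have $g\psi W_K\cap P=0$.
\item The set of maps $(g\psi)^*|_P$, $g\in\SU(M)$, has nonempty interior in $\Hom(P,W_K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in\Hom(W_K,(\psi W_K)^\perp)$, the operator $f\psi^*-\psi f^*$ lies in $\su(M)$ and sends $\psi$ to $f$. So the orbit of $\psi W_K$ is open in the Grassmannian of submodules isomorphic to $W_K$. The submodules that meet $P$ trivially are dense there, and this condition is Zariski open. This gives (1).

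For (2), we may now assume $\psi W_K\cap P=0$. Then $P$ projects injectively to $(\psi W_K)^\perp$. Since $D_K$ is semisimple, every element of $\Hom(P,W_K)$ equals $f^*|_P$ for some $f$ as above. Thus $g\mapsto(g\psi)^*|_P$ is a submersion at $g=1$.
\end{proof}

\begin{lemma}[Limits of long embeddings]\label{limit}
Let $\varphi,\chi_n:W_K\to V_K$ be isometric embeddings with $\|\chi_n\|\to\infty$. After passing to a subsequence, there are $g_n\in\U(V_K)$, a null embedding $\xi$ and a map $\beta:W_K\to V_K$ such that
\[
g_n\varphi=\chi_n,\qquad g_n/\|\chi_n\|\longrightarrow\beta\xi^*.
\]
\end{lemma}

\begin{proof}
We may assume that the graphs of the $\chi_n$ converge in the Grassmannian of $W_K\oplus V_K$. Thus there are automorphisms $b_n$ of the module $W_K$ with $b_n\to\alpha$ and $\chi_nb_n\to\kappa$, where $\ker\alpha\cap\ker\kappa=0$.

There is $f:\kappa W_K\to W_K$ for which $\alpha-f\kappa$ is invertible. Indeed, let $f\kappa$ vanish on a complement of $\ker\alpha$ containing $\ker\kappa$, and let it map $\ker\alpha$ isomorphically onto a complement of $\im\alpha$. So a generic $f$ has this property. By Lemma~\ref{general}(2), there is $h\in\U(V_K)$ such that $\alpha-\psi^*\kappa$ is invertible for $\psi=h\varphi$.

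Put $\delta_n=\psi-\chi_n$ and $e_n=\psi^*\delta_n$. Then $e_nb_n\to\alpha-\psi^*\kappa$. Hence $e_n$ is invertible for large $n$, and
\[
\rho_n=\delta_ne_n^{-1}=(\delta_nb_n)(e_nb_n)^{-1}
\]
converges to some $\rho:W_K\to V_K$. Consider $r_n=1-\delta_n\rho_n^*$. Since $\rho_n^*\psi=1$, we have $r_n\psi=\chi_n$. Since $\delta_n^*\delta_n=e_n+e_n^*$, we have
\[
r_n^*r_n=1-\rho_ne_n^*\rho_n^*-\rho_ne_n\rho_n^*+\rho_n(e_n+e_n^*)\rho_n^*=1 .
\]

Take $g_n=r_nh$. Along a subsequence $\delta_n/\|\chi_n\|\to\delta$, and then $g_n/\|\chi_n\|\to\ell=-\delta\rho^*h$. From $g_ng_n^*=1$ we get $\ell\ell^*=0$. So $\im\ell^*$ is totally isotropic. It lies in $h^{-1}\rho W_K$, so it is isomorphic to a submodule of $W_K$. Now $V_K$ contains $W_K\perp-W_K$, and hence a totally isotropic copy of $W_K$. By Witt's theorem, $\im\ell^*\subset\xi W_K$ for some null embedding $\xi$. Therefore $\ell=\beta\xi^*$ for some $\beta$.
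\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

In this section we take Lemma~\ref{key} for granted. The existence of a power system is unaffected by commensurability, since we may replace its elements by powers. It is also unaffected by dividing out a finite normal subgroup.

For an anisotropic space $Z$, the reductive group $\U(Z)$ is anisotropic. So, for $Z\subset V$ and $(V,W)$ admissible, the arithmetic subgroups of $\U(Z)$ are cocompact lattices in $\U(Z_K)$ \cite[\S4.5]{PlR}.

\begin{proof}[Proof of Theorem~\ref{main}]
We first treat an admissible pair $(V,W)$. Let $\Gamma$, $\Y$, $S$ be as in Lemma~\ref{key}. Since $\U(W_K)$ is noncompact, an arithmetic subgroup of $\U(W)$ contains an element $t$ of infinite order. After replacing $t$ by a power, we have $t_\varphi\in\Gamma$ for the four members of the quartet. As $\gamma t_\varphi\gamma^{-1}=t_{\gamma\varphi}$, the same holds for all $\varphi\in\Y$. Apply \eqref{relation} to $t^N$. Lemma~\ref{key} gives
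\[
\langle t_\varphi^N:\varphi\in S\rangle=\langle t_\varphi^N:\varphi\in\Y\rangle ,
\]
and the right side is normal in $\Gamma$.

Let $\Gamma^{\rm ad}$ be the image of $\Gamma$ in $\operatorname{Aut}(\su(V_K))$. It is a lattice of higher rank. No nontrivial power of $t_\varphi$ is a scalar, so our normal subgroup has infinite image in $\Gamma^{\rm ad}$. An infinite normal subgroup of such a lattice has finite index \cite[Chapter~IV]{Ma}. Thus the images of the $t_\varphi$, $\varphi\in S$, form a power system of $\Gamma^{\rm ad}$.

It remains to find admissible pairs.

\medskip
(1) We use the arithmeticity theorem \cite[Chapter~IX]{Ma} and the classification of classical groups \cite[\S2.3]{PlR}. They show that a cocompact lattice in $G$ is commensurable with $\Gamma^{\rm ad}$ for an arithmetic subgroup $\Gamma<\U(V)$ of the following kind. The algebra $D$ is $F$ or a quaternion division algebra with its standard involution, $V$ is anisotropic, and $\U(V)$ is noncompact at exactly one archimedean place $v_0$. We have $m\ge n\ge10$. The real rank of $G$ is the maximal number of orthogonal hyperbolic planes in $V_K$.

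A hyperbolic plane is a free module. Its rank is $w=2$ if $D_K$ is a division algebra, and $w=1$ if $D_K\cong M_2(K)$. In both cases $m\ge4w+2$. Since $V$ is dense in $V_K$ and the isometry class of a nondegenerate submodule is locally constant, there is a subspace $W\subset V$ for which $W_K$ is a hyperbolic plane.

At every archimedean place, $W$ embeds in $W^\perp$: at $v_0$ by the rank assumption, and elsewhere because $V$ is definite. By the Hasse principle \cite[Chapters~6 and~10]{Sch}, a space of the present kind of dimension at least five represents every nonzero value that it represents at all archimedean places. Apply this successively to the vectors of an orthogonal basis of $W$, using Witt cancellation. We find that $W$ embeds in $W^\perp$. So $(V,W)$ is admissible.

\medskip
(2) Here $G$ is the adjoint form of one of the groups in the table. We write $\mathbf H$ for the real quaternions and $\mathbf H_{\mathbb Q}$ for the rational Hamilton quaternions. The involution is the nontrivial automorphism of the quadratic extension of $F$, tensored in the last row with quaternion conjugation.
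\[
\begin{array}{c|c|c|c|c}
\text{group}&F&D&V&W\\ \hline
\SU(p,q)&\mathbb Q(\sqrt2)&F(\sqrt{-1})&\langle1\rangle^{p}\perp\langle-\sqrt2\rangle^{q}&\langle1,-\sqrt2\rangle\\
\SL_m(\mathbb R)&\mathbb Q(\sqrt2)&F(\sqrt[4]2)&\langle1\rangle^m&\langle1\rangle\\
\SL_m(\mathbb C)&\mathbb Q(\sqrt[3]2)&F(\sqrt{-1})&\langle1\rangle^m&\langle1\rangle\\
\SL_m(\mathbf H)&\mathbb Q(\sqrt2)&\mathbf H_{\mathbb Q}\otimes F(\sqrt[4]2)&\langle1\rangle^m&\langle1\rangle
\end{array}
\]
The place $v_0$ is the complex place in the third row, and the place with $\sqrt2>0$ in the others. At the other archimedean place, $V$ is positive definite. In the first row $p,q\ge3$ and $p+q\ge11$. In the other rows $m\ge6$, and $D_K$ is a product of two division algebras exchanged by the involution, so $W_K$ is a hyperbolic plane. All these pairs are admissible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Only finitely many conjugacy classes of $\Gamma$ move some point by at most $R$. By residual finiteness, some finite-index subgroup of $\Lambda$ avoids the nontrivial ones. It is torsion-free, and it contains $\Delta=\langle\gamma_1^N,\dots,\gamma_k^N\rangle$ for some $N$. This gives (1).

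Let $\Delta_0$ be the normal core of $\Delta$ in $\Lambda$. Then $\Lambda$ is generated by $\Delta$ and lifts of generators of the finite group $\Lambda/\Delta_0$. This gives (2).

For (3) we follow \cite[\S3]{LS}. We may replace $\Gamma$ by $\mathbf G(\mathbb Z)$, where $\mathbf G\subset\mathrm{GL}_s$ is the corresponding simply connected $\mathbb Q$-group. In these types the congruence kernel is central, hence finite \cite[\S9.5]{PlR}, \cite[Theorem~2]{PR}. By (2) and strong approximation, it suffices to bound $d(\overline\Lambda)$, where $\overline\Lambda$ is the closure of $\Lambda$ in $\overline\Gamma=\prod_p\mathbf G(\mathbb Z_p)$.

We use two facts from \cite[\S\S3.1--3.2]{LS}. There is a constant $c=c(\mathbf G)$ such that every closed subgroup of every $\mathbf G(\mathbb Z_p)$ has rank at most $c$. Also, $\overline\Lambda$ contains $\prod_{p\nmid N}\mathbf G(\mathbb Z_p)$ for some $N\le ci$. Thus
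\[
\overline\Lambda=\Lambda_N\times\prod_{p\nmid N}\mathbf G(\mathbb Z_p),\qquad
\Lambda_N<\prod_{p\mid N}\mathbf G(\mathbb Z_p).
\]
The second factor is a quotient of $\overline\Gamma$, so its rank is at most $d(\Gamma)$. The rank of $\Lambda_N$ is at most $c$ times the number of prime divisors of $N$, which is $O(\log i/\log\log i)$. If $\Lambda$ is the principal congruence subgroup of level $N$, the same decomposition holds and $\Lambda_N$ is a product of pro-$p$ groups for distinct $p$. Then $d(\Lambda_N)\le c$.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{keyproof}

We show that every sufficiently long element of $\Y$ is obtained from shorter ones. By Lemma~\ref{limit}, it will be enough to do this with the length $\|\psi\|$ replaced by $\|\xi^*\psi\|$, for each null embedding $\xi$.

For $\varphi\in\Y$, put
\[
\varphi^\perp=(\varphi W)^\perp\subset V,\qquad
L_\varphi=\SU(\varphi^\perp_K)^\circ,\qquad
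\Gamma_\varphi=\Gamma\cap L_\varphi .
\]
The group $\Gamma_\varphi$ fixes $\varphi$ and is a Zariski dense lattice in $L_\varphi$.

Each $\varphi\in\Y$ belongs to a quartet contained in $\Y$. Fix one, and let $\varphi'$ be its member orthogonal to $\varphi$. Applying $\gamma\in\Gamma_\varphi$ gives another quartet in $\Y$ containing $\varphi$. We call its other three members the {\it $\gamma$-companions} of $\varphi$. They have the form
\begin{equation}\label{companions}
a\varphi+b\gamma\varphi',\qquad b\ne0,
\end{equation}
where $a=0$ for one of them, and $|a|\in\{\frac35,\frac45\}$ for the other two.

We say that $\varphi$ is {\it regular} for a null embedding $\xi$ if $\xi^*\varphi$ is invertible and
\begin{equation}\label{irrational}
V\cap(\varphi W_K+\xi W_K)=\varphi W .
\end{equation}
The following is a statement of Oppenheim type, and it is proved in the way such statements usually are.

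\begin{lemma}[Density]\label{density}
If $\varphi$ is regular for $\xi$, then $\Gamma_\varphi\xi$ is dense in $L_\varphi\xi$. Moreover, $\inf_{\gamma\in\Gamma_\varphi}\|\xi^*\gamma\varphi'\|=0$.
\end{lemma}

\begin{proof}
Put $e=\varphi^*\xi$ and $\xi'=\xi-\varphi e$. Then $\xi'$ maps into $\varphi^\perp_K$, and $\xi'^*\xi'=-e^*e$. So $P=\xi'W_K$ is a hyperbolic plane. By \eqref{irrational}, $P\cap V=0$. Write $\varphi^\perp_K=P\perp C$. The module $C$ is free of rank $m-2w\ge2w+2$, and it contains a hyperbolic plane. Hence $J=\SU(C)^\circ$ is a noncompact almost simple Lie group, and is generated by unipotent one-parameter subgroups. It fixes $\xi$.

By Ratner's theorem \cite{Ra}, the closure of $\Gamma_\varphi J$ equals $\Gamma_\varphi H$ for a closed subgroup $H\supset J$ of $L_\varphi$ in which $H\cap\Gamma_\varphi$ is a lattice. Let $\mathbf M$ be the Zariski closure of $H\cap\Gamma_\varphi$ in $\SU(\varphi^\perp)$. It is defined over $F$. The Zariski closure of a lattice in $H$ contains every unipotent one-parameter subgroup of $H$, by the Borel density theorem in the form of \cite[\S2]{Sh}. So $\mathbf M\supset J$.

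We claim that $\mathbf M=\SU(\varphi^\perp)$. To prove this, extend scalars from $K$ to $\mathbb C$, and let $\mathfrak m$ be the Lie algebra of $\mathbf M$. We have
\[
\su(\varphi^\perp)=\su(C)\oplus\mathfrak q\oplus\mathfrak z,
\]
where $\mathfrak z$ is the centralizer of $\su(C)$, and $\mathfrak q\cong\Hom(P,C)$ consists of the elements that map $P$ to $C$ and $C$ to $P$. The algebra $\su(C)$ is $\mathfrak{so}_j$ or $\mathfrak{sp}_j$ with $j\ge6$, or $\mathfrak{sl}_j$ with $j\ge4$. Its representation on $\mathfrak q$ is a sum of copies of the standard representation and its dual. So the three summands have no irreducible constituent in common, and
\[
\mathfrak m=\su(C)\oplus(\mathfrak m\cap\mathfrak q)\oplus(\mathfrak m\cap\mathfrak z).
\]
Since $\su(C)$ generates the associative algebra $\End(C)$, the space $\mathfrak m\cap\mathfrak q$ is an $\End(C)$-submodule of $\Hom(P,C)$. It therefore consists of all maps vanishing on some submodule $P_0\subset P$. This submodule is killed by the first two summands of $\mathfrak m$. It is preserved by the third, which normalizes $\mathfrak m\cap\mathfrak q$.

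Let $\sigma\in\operatorname{Aut}(\mathbb C/F)$. Then $\su(\sigma C)\subset\sigma\mathfrak m=\mathfrak m$, so $\su(\sigma C)$ preserves $P_0$. A nonzero $\su(\sigma C)$-invariant submodule of $\sigma C$ has dimension at least $\frac12\dim C$, which exceeds $\dim P$. It follows that $P_0\subset\sigma P$. The intersection of all the $\sigma P$ is Galois invariant, so it is spanned by vectors of $V$, and hence is zero. Thus $P_0=0$ and $\mathfrak q\subset\mathfrak m$. Since $\mathfrak q+[\mathfrak q,\mathfrak q]$ is a nonzero ideal of the simple algebra $\su(\varphi^\perp)$, the claim follows.

We return to $K$. The sum of the conjugates of $\su(C)$ under $H\cap\Gamma_\varphi$ is a $K$-subspace of $\operatorname{Lie}(H)$, and by the claim it is an ideal of $\su(\varphi_K^\perp)$. So $H=L_\varphi$. As $J$ fixes $\xi$, the first assertion follows.

By Witt's theorem, some $g\in\U(\varphi^\perp_K)$ maps $\varphi'W_K$ into $C$. The quotient $\U(\varphi^\perp_K)/L_\varphi$ is detected by the reduced norm and, for real quadratic forms, the spinor norm. These invariants take all their values on a hyperbolic plane, so $\U(\varphi^\perp_K)=\U(C)L_\varphi$. We may therefore take $g\in L_\varphi$. Then $(g^{-1}\xi)^*\varphi'=\xi^*g\varphi'=0$, and the second assertion follows from the first.
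\end{proof}

We say that $\varphi\in\Y$ is {\it $\xi$-reducible} if
\[
\varphi\in\cl\{\psi\in\Y:\|\xi^*\psi\|<\varepsilon\}\qquad\text{for every }\varepsilon>0 .
\]
If the three $\gamma$-companions of $\varphi$ are $\xi$-reducible for some $\gamma$, then so is $\varphi$.

\begin{lemma}[Reduction]\label{reduction}
Every $\varphi\in\Y$ is $\xi$-reducible for every null embedding $\xi$.
\end{lemma}

\begin{proof}
Put $\Xi=\xi W_K$. Let $\mathcal U$ be the countable set of subspaces of $V$ of dimension $w+1$. We weaken the assumptions in four steps.

\medskip
{\it Step 1: $\xi^*\varphi$ is invertible, and $\Xi\cap U_K=0$ for all $U\in\mathcal U$.}
If a vector $x\in V\setminus\varphi W$ lay in $\varphi W_K+\Xi$, then $\Xi$ would meet $(\varphi W+xD)_K$ nontrivially. So $\varphi$ is regular. Fix $\varepsilon>0$. By Lemma~\ref{density}, we can choose $\gamma\in\Gamma_\varphi$ with $\|\xi^*\gamma\varphi'\|$ as small as we like, and in particular less than $\varepsilon$. By \eqref{companions}, the other two $\gamma$-companions $\psi$ then have $\xi^*\psi$ invertible and
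\[
\|\xi^*\psi\|\le\tfrac9{10}\|\xi^*\varphi\| .
\]
They again satisfy the assumptions of this step. We conclude by induction on the least $j\ge0$ with $(\frac9{10})^j\|\xi^*\varphi\|<\varepsilon$.

\medskip
{\it Step 2: $\varphi$ is regular for $\xi$.}
The projection to $\varphi^\perp_K$ maps $\Xi$ isomorphically onto a hyperbolic plane $P$. Let $U\in\mathcal U$. By Lemma~\ref{general}(1), for generic $g\in L_\varphi$ the module $gP$ meets the projection of $U_K$ trivially. Then $g\Xi\cap U_K=0$. By Baire's theorem, one $g$ works for all $U$.

Since $(g\xi)^*\varphi=\xi^*\varphi$, Step~1 applies to $g\xi$. Given $\varepsilon$, there are therefore $\psi_1,\dots,\psi_s\in\Y$ with $\varphi\in\cl\{\psi_1,\dots,\psi_s\}$ and $\|(g\xi)^*\psi_j\|<\varepsilon$. By Lemma~\ref{density}, these finitely many strict inequalities remain true when $g$ is replaced by a suitable $\gamma\in\Gamma_\varphi$. Then
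\[
\varphi=\gamma^{-1}\varphi\in\cl\{\gamma^{-1}\psi_1,\dots,\gamma^{-1}\psi_s\},\qquad
\|\xi^*\gamma^{-1}\psi_j\|<\varepsilon .
\]

\medskip
{\it Step 3: $\varphi W_K\cap\Xi=0$.}
The module $\Xi$ has length two. So the sum of all the submodules $\Xi\cap U_K$, $U\in\mathcal U$, is the sum of two of them. Hence there is a subspace $Z\subset V$ with
\[
\dim Z\le2w+2,\qquad \Xi\cap U_K\subset Z_K\quad\text{for all }U\in\mathcal U .
\]

We claim that every $\psi\in\Y$ with $\psi W\cap Z=0$ satisfies \eqref{irrational}. Suppose that $x\in V\setminus\psi W$ and $x=y+\zeta$, with $y\in\psi W_K$ and $\zeta\in\Xi$. Then $\zeta\in(\psi W+xD)_K$, so $\zeta\in Z_K$. Thus $x$ lies in $V\cap(\psi W\oplus Z)_K=\psi W\oplus Z$, and uniqueness of the decomposition gives $\zeta\in Z$. But $\zeta$ is isotropic and $V$ is anisotropic. So $\zeta=0$ and $x\in\psi W$, a contradiction.

Now let $\gamma\in\Gamma_\varphi$ be generic. Since $\dim Z\le m-2w$, Lemma~\ref{general}(1) shows that $\gamma\varphi'W$ meets the projection of $Z$ to $\varphi^\perp$ trivially. By \eqref{companions}, each $\gamma$-companion $\psi$ then has $\psi W\cap Z=0$. Next, the projection $\xi'$ of $\xi$ to $\varphi^\perp_K$ is injective by assumption. By Lemma~\ref{general}(2), the maps $\xi'^*g\varphi'$, $g\in\SU(\varphi_K^\perp)$, cover an open subset of $\End(W_K)$. Hence
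\[
\xi^*\psi=a\,\xi^*\varphi+b\,\xi'^*\gamma\varphi'
\]
is invertible for generic $\gamma$. So all three $\gamma$-companions are regular, and Step~2 applies to them.

\medskip
{\it Step 4: the general case.}
By Lemma~\ref{general}(1), for generic $\gamma\in\Gamma_\varphi$ the module $\gamma\varphi'W_K$ meets the projection of $\Xi$ to $\varphi^\perp_K$ trivially. Then each $\gamma$-companion $\psi$ has $\psi W_K\cap\Xi=0$, and Step~3 applies to it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
The set $\Y$ lies in an $\mathcal O_F$-lattice of $\Hom_D(W,V)$ and is bounded at the archimedean places other than $v_0$. So it has only finitely many elements below any given norm. Let
\[
S=\bigl\{\chi\in\Y:\ \chi\notin\cl\{\psi\in\Y:\|\psi\|<\|\chi\|\}\bigr\}.
\]
Induction on the norm gives $\Y\subset\cl(S)$. We show that $S$ is finite.

Otherwise there are $\varphi\in\Y$ and $\gamma_n\in\Gamma$ with $\chi_n=\gamma_n\varphi\in S$ and $\|\chi_n\|\to\infty$. Take $g_n,\beta,\xi$ from Lemma~\ref{limit}. The element $g_n^{-1}\gamma_n$ fixes $\varphi$, so it lies in $\U(\varphi^\perp_K)$. The stabilizer of $\varphi$ in $\Gamma$ is cocompact in this group. Multiplying $\gamma_n$ on the right by elements of the stabilizer, and passing to a subsequence, we may assume $g_n^{-1}\gamma_n\to l\in\U(\varphi^\perp_K)$. Then
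\[
\gamma_n/\|\chi_n\|\longrightarrow\beta\eta^*,
\]
where $\eta=l^{-1}\xi$ is a null embedding.

By Lemma~\ref{reduction}, $\varphi\in\cl\{\psi_1,\dots,\psi_s\}$ for some $\psi_j\in\Y$ with $\|\beta\eta^*\psi_j\|<1$. For large $n$ we obtain
\[
\chi_n\in\cl\{\gamma_n\psi_1,\dots,\gamma_n\psi_s\},\qquad\|\gamma_n\psi_j\|<\|\chi_n\| .
\]
This contradicts $\chi_n\in S$.
\end{proof}

\section{Two generators}

In this section $F\ne\mathbb Q$ is totally real, $v_0$ is a real place, and $V$ is a quadratic space over $F$ that is definite at all other real places. After rescaling, it is positive definite there. The arithmetic subgroups of $\Spin(V)$ give cocompact lattices in $\SO(p,q)$, where $(p,q)$ is the signature at $v_0$.

\begin{theorem}\label{two}
There is a number $q_0=q_0(F)$ such that, if $\min(p,q)\ge q_0$, then every arithmetic subgroup $\Lambda$ of $\Spin(V)$ contains a two-generator subgroup of finite index.
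\end{theorem}

Arguing as in Corollary~\ref{cor}, we get $d(\Lambda)\le d(\widehat\Lambda)+2$. We also see that each of the corresponding closed locally symmetric manifolds has finite covers of arbitrarily large injectivity radius whose fundamental groups are generated by two elements.

Every subspace $U\subset V$ is nondegenerate, and $\Spin(U)$ is the pointwise stabilizer of $U^\perp$ in $\Spin(V)$. Spin groups of orthogonal subspaces commute. Call $U$ {\it large} if its Witt index at $v_0$ is at least five. For large $U$ we use two known facts.
\begin{itemize}
\item $\Spin(U)$ has strong approximation with respect to $v_0$ \cite[Theorem~7.12]{PlR}.
\item Every arithmetic subgroup of $\Spin(U)$ is a congruence subgroup. Indeed, the congruence kernel is central \cite{Kn}, \cite[\S9.5]{PlR}, and it is trivial by \cite[\S3.5, Theorems~2 and~3]{PR}, because the real group at $v_0$ is not simply connected.
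\end{itemize}
A subgroup $\Delta$ of an arithmetic group $\Lambda<\Spin(V)$ {\it fills} $U$ if $\Delta\cap\Spin(U)$ has finite index in $\Lambda\cap\Spin(U)$. It then fills every subspace of $U$. The next lemma is proved in the appendix.

\begin{lemma}[Sums of subspaces]\label{sum}
If $\Delta$ fills $U_1$ and $U_2$, and $U_1\cap U_2$ is large, then $\Delta$ fills $U_1+U_2$.
\end{lemma}

To pack a power system into one element, we use the commutator trick by which B.~H. and H.~Neumann \cite{NN} embed countable groups in two-generator groups. It needs an element that shifts many orthogonal subspaces. We must find one in an arbitrarily deep congruence subgroup.

\begin{proof}[Proof of Theorem~\ref{two}]
Choose $\theta\in F$ negative at $v_0$ and positive at the other real places. Put $W=\langle1,\theta\rangle$ and $B=W^{\perp5}$. The pair $(B\perp B,W)$ is admissible. By Section~\ref{mainproof}, an arithmetic subgroup of $\Spin(B\perp B)$ has a power system $\{s_1,\dots,s_k\}$. Put $r=2^{k+1}$ and $q_0=10(r+1)$. We use one $k$ for all the finitely many choices of $v_0$.

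By the Hasse--Minkowski theorem, $V$ contains an orthogonal sum
\[
Z=B_0\perp\dots\perp B_r
\]
of copies of $B$. The cyclic shift $B_i\to B_{i+1}$, extended by the identity on $Z^\perp$, has odd order. So it lifts to an $F$-point $h_0$ of $\Spin(V)$. Put $Z_0=B_0\perp\dots\perp B_{r-1}$ and $\mathbf L=\Spin(Z_0^\perp)$. Every $h\in h_0\mathbf L$ satisfies $h^iB_0=B_i$ for $0\le i\le r$.

For generic $h\in h_0\mathbf L$, the subspaces $h^iB_0$, $i\ge0$, span $V$. This condition is Zariski open. To see that it is nonempty over $\mathbb C$, take an orthonormal basis of $Z$ permuted by $h_0$, and insert an orthonormal basis of $Z^\perp$ into one of its cycles, between $B_r$ and $B_0$. A sign at the last step makes the determinant one.

\medskip
We claim that $h_0\mathbf L(F_v)$ contains a unipotent element for every finite place $v$. Consider
\[
R=\mathbb Q[z,z^{-1}]/\bigl((z-1)^{2r+1}\bigr),
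\]
with basis $z^{-r},\dots,z^r$. Let $\tau:R\to\mathbb Q$ be the coefficient of $z^0$ in this basis. The form $(f,f')=\tau(f(z)f'(z^{-1}))$ is symmetric. Multiplication by $z$ is a unipotent isometry, and $1,z,\dots,z^r$ are orthonormal. Let $R_0$ be the quotient of $R$ by the radical of the form.

The space $R_0\otimes B$ is nondegenerate, of dimension at most $10(2r+1)\le\dim V-3$. So it embeds in $V$ over $F_v$. By Witt's theorem, we may arrange that the embedding restricts to the given identification of $z^i\otimes B$ with $B_i$ for $0\le i\le r$. Extend multiplication by $z$ by the identity on the orthogonal complement. This unipotent isometry agrees with $h_0$ on $Z_0$. Its unipotent lift $u_v$ to the spin group proves the claim.

\medskip
The group $\Lambda$ contains $\Spin(V)(F)\cap\prod_v\mathcal K_v$ for some compact open subgroup $\prod_v\mathcal K_v$ of the finite adelic group. Let $T$ be a nonempty finite set of finite places such that $h_0\in\mathcal K_v$ for $v\notin T$. For $v\in T$, the Jacobson--Morozov theorem gives $x_v\in\Spin(V)(F_v)$ with $x_vu_vx_v^{-1}\in\mathcal K_v$. By strong approximation, there is $x\in\Spin(V)(F)$ with $xu_vx^{-1}\in\mathcal K_v$ for $v\in T$ and $x\in\mathcal K_v$ for $v\notin T$. By strong approximation for $\mathbf L$, there is a generic $h\in h_0\mathbf L(F)$ that is close to $u_v$ for $v\in T$ and lies in $\mathcal K_v$ for $v\notin T$. Then $xhx^{-1}\in\Lambda$. Replacing $\Lambda$ by $x^{-1}\Lambda x$, we may assume $h\in\Lambda$.

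\medskip
Identify $B\perp B$ with $U=B_0\perp B_1$. Replace the $s_j$ by a common power, so that they lie in $\Lambda$. Put
\[
g=\prod_{j=1}^kh^{2^j}s_jh^{-2^j},\qquad \Delta=\langle g,h\rangle<\Lambda .
\]
The subspaces $h^cB_0$ with $|c|\le2^k$ are mutually orthogonal. Hence so are the subspaces $h^cU$ with $c$ even and $|c|<2^k$. The element $g_i=h^{-2^i}gh^{2^i}$ is the product of $s_i$ and of one element of $\Spin(h^{2^j-2^i}U)$ for each $j\ne i$. A nonzero difference $2^j-2^i$ determines $i$ and $j$. It follows that
\[
[g_i,g_j]=[s_i,s_j],
\]
and that $g_i$ acts on $\Spin(U)$ by conjugation as $s_i$ does. So $\Delta$ contains the commutator subgroup of $\langle s_1,\dots,s_k\rangle$. The latter group is an arithmetic subgroup of $\Spin(U)$ and has property (T). Thus $\Delta$ fills $U$.

Since $h\in\Delta$, it fills every $h^jU$. The intersection of $h^jU$ with $B_0+hB_0+\dots+h^jB_0$ contains the large subspace $h^jB_0$. By Lemma~\ref{sum} and induction, $\Delta$ fills $\sum_jh^jB_0=V$. So $\Delta$ has finite index in $\Lambda$.
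\end{proof}

\begin{remark}
The proofs give no explicit value for $k$ or $q_0(F)$, and we do not know whether $q_0$ can be chosen independently of $F$. We do not settle Question~\ref{question} in real rank two, where the group $J$ of Lemma~\ref{density} is compact. We also do not treat the exceptional groups, or the lattices $\SL_1(D)$ of type $A$.
\end{remark}

\section*{Appendix: Sums of subspaces}

We prove Lemma~\ref{sum} by Kneser's method \cite{Kn} of moving a vector with the stabilizers of two others. Erovenko and Rapinchuk \cite{ER} use the same method for bounded generation. Write $Q(x)=(x,x)$. We need three standard facts.

\begin{enumerate}
\item[(i)] A unimodular lattice of rank at least five over the integers of a nondyadic local field represents every local integer primitively. Its spin group is transitive on the primitive vectors of given norm. This is Eichler's criterion, as the lattice contains two orthogonal hyperbolic planes.
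\item[(ii)] If $U$ is large and $c\in F^\times$, then the $F$-points of the quadric $Q=c$ in $U$ are dense in its adelic points away from $v_0$ \cite[66:3 and 104:3]{OM}.
\item[(iii)] Let $U$ be large, and let $\mathcal K=\prod_{v\ne v_0}\mathcal K_v$ be a compact open subgroup of the adelic points of $\Spin(U)$ away from $v_0$. If $x,y\in U$ are nonzero and $y\in\mathcal K_vx$ for all $v\ne v_0$, then $y\in(\Spin(U)(F)\cap\mathcal K)x$.
\end{enumerate}
To see (iii), take an element of $\SO(U)$ sending $x$ to $y$. Its spinor norm can be corrected in $\SO(x^\perp)$ \cite[101:8]{OM}. Lift the result to $\Spin(U)$, and move it into $\mathcal K$ by strong approximation in $\Spin(x^\perp)$.

\begin{proof}[Proof of Lemma~\ref{sum}]
Put $I=U_1\cap U_2$, and choose a basis $x_1,\dots,x_s$ of $U_1+U_2$ modulo $I$ from $U_1\cup U_2$. Then $\Delta$ fills each $I+Fx_j$. Suppose that the lemma is known for two hyperplanes in their sum. Induction on the size of $A$ then shows that $\Delta$ fills $I+\sum_{j\in A}Fx_j$ for all $A\subset\{1,\dots,s\}$.

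So we may assume that $V=U_1+U_2$, $U_1=a^\perp$ and $U_2=b^\perp$, where $a,b$ are linearly independent. We will find a finite-index subgroup $\Lambda'<\Lambda$ with $\Lambda'a\subset\Delta a$. This suffices, because $\Delta$ contains a finite-index subgroup of the stabilizer of $a$ in $\Lambda$.

Fix a $\Lambda$-invariant $\mathcal O_F$-lattice $M\subset V$. For $c\in\{a,b\}$, the congruence subgroup property gives
\[
\Delta\supset\Delta_c=\Spin(c^\perp)(F)\cap\prod_{v\ne v_0}\mathcal K_{c,v}
\]
for some compact open adelic subgroup. Choose a finite set $T$ of places other than $v_0$, containing the dyadic places and the remaining real places. Call the finite places outside $T$ {\it good}. We take $T$ so large that, for good $v$, the lattice $M_v$ is unimodular and contains $a,b$; the numbers $Q(a)$, $Q(b)$ and the Gram determinant of $a,b$ are units; and $\mathcal K_{c,v}$ is the full stabilizer of $M_v$. By (i), for good $v$:
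\begin{itemize}
\item[$(*)$] two vectors of $M_v$ with the same norm and the same product with $c$, neither proportional to $c$ modulo $v$, lie in one $\mathcal K_{c,v}$-orbit.
\end{itemize}

Let $\Sigma$ be the quadric $Q(x)=Q(a)$. For $x\in\Sigma$, let $y_0(x)$ be the vector in the span of $a,b$ with
\[
(y_0(x),a)=(x,a),\qquad (y_0(x),b)=(a,b),
\]
and put $\nu(x)=Q(a)-Q(y_0(x))$. This is a polynomial of degree two in $(x,a)$.

The map $\Spin(a^\perp)\times\Spin(b^\perp)\to\Sigma$, $(s,s')\mapsto ss'a$, is dominant. Indeed, $(s'a,a)$ is not constant, and the generic level sets of $(\,\cdot\,,a)$ on $\Sigma$ are $\Spin(a^\perp)$-orbits. So, for $v\in T$, the set $\mathcal K_{a,v}\mathcal K_{b,v}a$ contains a nonempty open set $O_v\subset\Sigma(F_v)$. Shrink it so that on $O_v$
\[
(x,a)\ne\pm Q(a),\qquad (x,b)\ne\pm(a,b),\qquad \nu(x)\ne0 .
\]

Let $\overline\Delta$ be the closure of $\Delta$ in $\prod_{v\in T}\Spin(V)(F_v)$. It is compact. By strong approximation it contains $\prod_{v\in T}\mathcal K_{c,v}$ for $c=a,b$. Thus the orbit $\overline\Delta a$ contains $O=\prod_{v\in T}O_v$, and is compact and open in $\prod_{v\in T}\Sigma(F_v)$. Its setwise stabilizer is an open subgroup, and so meets $\Lambda$ in a subgroup $\Lambda'$ of finite index.

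Let $x\in\Lambda'a$. We show that $x\in\Delta a$, and we are free to move $x$ by $\Delta$. Since $\Delta x$ is dense in $\overline\Delta a$, we may assume $x\in O$.

If $x$ is proportional to $a$ modulo a good place $v$, then $x\equiv\pm a$, so $(x,b)\equiv\pm(a,b)$. The last congruence holds at only finitely many $v$, and $(x,b)$ is unchanged by $\Delta_b$. At each of these places, $(*)$ shows that $\mathcal K_{b,v}x$ contains a vector not proportional to $a$ modulo $v$. By strong approximation, we may therefore move $x$ by $\Delta_b$ so that it stays in $O$ and is not proportional to $a$ modulo any good place.

Now consider the quadric
\[
Y=\{y_0(x)+z:\ z\in I,\ Q(z)=\nu(x)\}.
\]
It consists of the $y\in\Sigma$ with $(y,a)=(x,a)$ and $(y,b)=(a,b)$. For $v\ne v_0$, put $Y_v=\mathcal K_{a,v}x\cap\mathcal K_{b,v}a$. This set is open in $Y(F_v)$, because the component of $x$ in $a^\perp$ and the component of $a$ in $b^\perp$ have nonzero norm. For $v\in T$, it is nonempty because $x\in O_v$. For good $v$, it contains $y_0(x)+z$ for every primitive $z\in M_v\cap I_v$ with $Q(z)=\nu(x)$, by $(*)$. So it is nonempty by (i), and it contains all integral points of $Y$ when $\nu(x)$ is a unit at $v$.

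By (ii), there is $y\in Y(F)$ lying in every $Y_v$. By (iii), applied in $a^\perp$ and in $b^\perp$, we have $y\in\Delta_ax$ and $y\in\Delta_ba$. Hence $x\in\Delta a$.
\end{proof}

\end{document}
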